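\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newcommand{\sM}{\mathcal M}
\newcommand{\sE}{\mathcal E}
\newcommand{\sW}{\mathcal W}

\title{Lower bounds for dilatations of pseudo-Anosov maps with many singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hironaka and Kin constructed pseudo-Anosov maps on the closed genus--$g$ surface with dilatation $\lambda^g<2+\sqrt3$. The golden ratio conjecture predicts that the optimal asymptotic constant is $2.618\ldots$, while the known lower bound is $1.378\ldots$. We prove that $\lambda^{g-1}>2.3$ unless the mapping torus is one of finitely many closed $3$--manifolds. In large genus the bound therefore holds for every map fixing no nonzero homology class. Among such maps, we prove the conjecture for those with at most $g/6$ three-pronged singularities. We also determine the least normalized dilatation of a pseudo-Anosov map with at least two orbits of punctures and arbitrary interior singularities.
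\end{abstract}

\maketitle

\section{Introduction}

This paper gives lower bounds for dilatations that are not weakened by a large number of singularities. Surfaces are connected and oriented, and maps preserve orientation. Write $\sM_g$ for the mapping class group of the closed surface $F_g$ of genus $g\ge2$. For a set $\Gamma$ of mapping classes, $\delta(\Gamma)$ is the logarithm of the least dilatation of a pseudo-Anosov element of $\Gamma$. Put $\mu=(1+\sqrt5)/2$.

Hironaka and Kin \cite{HK} proved that
$$
\delta(\sM_g)\le\delta(\sM_{g,\mathrm{hyp}})\le\delta(\mathcal B(D,2g+1))<\frac{\log(2+\sqrt3)}{g},
$$
where the middle terms refer to hyperelliptic classes and to braids on $2g+1$ strands. For these two terms the constant is asymptotically optimal, by Tsang and Zeng \cite{TZ}. For the first term, Hironaka \cite{Hir}, Aaber and Dunfield \cite{AD}, and Kin and Takasawa \cite{KT2} obtained
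$$
\limsup_{g\to\infty}\, g\,\delta(\sM_g)\le\log\mu^2=0.9624\ldots.
$$
The \emph{golden ratio conjecture} \cite{Hir} asserts that $g\,\delta(\sM_g)$ converges to this number, which would answer a question of McMullen \cite{McM00}.

The first lower bound of order $1/g$ is due to Penner \cite{Pen}. Building on McMullen \cite{McM15}, Hironaka and Tsang \cite{HT} and Tsang \cite{Tsa} proved $\lambda^{|\chi|}\ge\mu^4$, with finitely many exceptions, when all singularities are punctures (see also Boissy and Lanneau \cite{BL}). A map of $F_g$ can have $4g-4$ singularities, and puncturing them triples $|\chi|$. So these results give only $\liminf g\,\delta(\sM_g)\ge\frac13\log\mu^2=0.3208\ldots$.

Call $\phi\in\sM_g$ \emph{acyclic} if it fixes no nonzero class in $H_1(F_g;\mathbb R)$, and let $\sM_{g,\mathrm{ac}}$ be the set of acyclic classes.

\begin{thm}\label{main-thm}
There is a finite set $\sE$ of closed $3$--manifolds with the following property. For all $g\ge2$, every pseudo-Anosov $\phi\in\sM_g$ whose mapping torus is not in $\sE$ satisfies
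$$\lambda(\phi)^{g-1}>2.3.$$
In particular,
$$
0.832<\liminf_{g\to\infty}\, g\,\delta(\sM_{g,\mathrm{ac}})\le\limsup_{g\to\infty}\, g\,\delta(\sM_{g,\mathrm{ac}})\le0.9624\ldots.
$$
\end{thm}

The elements of $\sE$ are the closed mapping tori themselves, with no drilling or Dehn filling. With a restriction on the three-pronged singularities alone, we reach the conjectured constant.

\begin{thm}\label{golden-thm}
Let $\Gamma_g\subset\sM_{g,\mathrm{ac}}$ consist of the pseudo-Anosov classes with at most $g/6$ three-pronged singularities. Then
$$\lim_{g\to\infty} g\,\delta(\Gamma_g)=\log\mu^2.$$
\end{thm}

Here the foliations need not be orientable, and the other singularities may have any number and any periods. The same estimates give a sharp bound for punctured surfaces. Let $\lambda_0=2.2966\ldots$ be the largest root of $t^4-2t^3-2t+1$.

\begin{thm}\label{punctured-thm}
Let $\Phi$ be a pseudo-Anosov map of a finite type surface $F$ with at least two orbits of punctures. Then
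$$\lambda(\Phi)^{|\chi(F)|}\ge\lambda_0^2=5.274\ldots,$$
and equality occurs on the twice-punctured torus.
\end{thm}

The extremal example is a fibration of the Whitehead link exterior, whose entropy was computed by Kin, Kojima and Takasawa \cite{KKT}. We do not prove the full golden ratio conjecture. Moreover, a manifold in $\sE$ might fiber in infinitely many genera, so Theorem~\ref{main-thm} is not an unconditional bound on $\delta(\sM_g)$.

Section~\ref{prelim-section} collects the known results that we use. In Section~\ref{main-section} we derive an inequality for dilatations from the veering triangulation, in which each orbit of singularities has its own weight, and we prove the three theorems. Widths of edges were used to compare dilatations with the size of this triangulation by Agol \cite{Agol}, Agol and Tsang \cite{AT} and Tsang \cite{Tsa}. Section~\ref{discussion-section} describes what remains of the conjecture.

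\section{Preliminaries}\label{prelim-section}

We recall facts on mapping tori (Section~\ref{tori-section}), the magic manifold (Section~\ref{magic-section}) and veering triangulations (Section~\ref{veering-section}).

\subsection{Mapping tori}\label{tori-section}

Let $\Phi\colon F\to F$ be pseudo-Anosov with dilatation $\lambda$. Remove all singularities from $F$ to obtain $F^\circ$, and let $M^\circ$ be the mapping torus of $\Phi|_{F^\circ}$. A cusp $c$ of $M^\circ$ corresponds to an orbit of punctures or singularities. If this orbit has $n_c$ points, each $k_c$--pronged, put $P_c=k_cn_c$. The Euler--Poincar\'e formula gives $2|\chi(F^\circ)|=\sum_cP_c$, and hence
\begin{equation}\label{euler-eqn}
6|\chi(F)|=\sum_{c\ \text{punctured}}3P_c+\sum_{c\ \text{interior}}3\Bigl(1-\frac2{k_c}\Bigr)P_c.
\end{equation}
Every coefficient here is at least $1$, since $k_c\ge3$ for interior singularities.

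\begin{thm}[Hironaka--Tsang \cite{HT}]\label{HT-thm}
If $M^\circ$ has at least two cusps, then $\lambda^{|\chi(F^\circ)|}\ge\mu^4$.
\end{thm}

\begin{thm}[Farb--Leininger--Margalit \cite{FLM}]\label{FLM-thm}
For each $C$, the pseudo-Anosov maps with $\chi(F)<0$ and $\lambda^{|\chi(F)|}\le C$ give only finitely many manifolds $M^\circ$.
\end{thm}

\begin{lem}\label{short-lem}
Let $\phi_j\in\sM_{g_j}$ be pseudo-Anosov classes with pairwise non-homeomorphic mapping tori and with $g_j\log\lambda(\phi_j)$ bounded. Then, along a subsequence, $M^\circ$ is constant, $g_j\to\infty$, and $\phi_j$ has two orbits of singularities with $o(g_j)$ points each.
\end{lem}

\begin{proof}
By Theorem~\ref{FLM-thm} we may fix $M^\circ$. Let $a_j\in H^1(M^\circ;\mathbb Z)$ be the class of the fibration. Its Thurston norm is $|\chi(F^\circ)|\le6g_j-6$, and this is a true norm because $M^\circ$ is hyperbolic. The mapping torus of $\phi_j$ is the filling of $M^\circ$ along the boundary slopes of $a_j$. So the $a_j$ are distinct, and $g_j\to\infty$.

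Pass to a subsequence so that on each cusp the slopes are constant or pairwise distinct. They vary on at least one cusp. Suppose they vary on only one, and fill the others. The resulting manifold has one boundary torus, on which infinitely many slopes are rationally null-homologous. This contradicts Poincar\'e duality. So the slopes vary on two cusps.

On such a cusp $c$, the restriction of $a_j$ has norm $O(g_j)$. It equals $n_c$ times a primitive class, and these primitive classes are pairwise distinct. Hence $n_c=o(g_j)$.
\end{proof}

\subsection{The magic manifold}\label{magic-section}

The \emph{magic manifold} is the exterior of the $3$--chain link. The following facts are from \cite{KT1,KT2,KKT}. Up to symmetry, its fibrations correspond to primitive integer triples $(x,y,z)$ with $x,y>0$ and $x,y>z$. The fiber has $|\chi|=x+y-z$, and the dilatation is the largest root of
\begin{equation}\label{magic-eqn}
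t^{x+y-z}-t^x-t^y-t^{x-z}-t^{y-z}+1.
\end{equation}
There are no interior singularities. The three cusps have $P_c=x$, $y$ and $x+y-2z$, and the third has $n_c=\gcd(z,x+y)$.

\begin{thm}[Kin--Kojima--Takasawa {\cite[Theorem 1.4]{KKT}}]\label{KKT-thm}
Consider the monodromies of fibrations of the magic manifold with no $1$--pronged puncture, and fill in the punctures. If $\widehat\delta_g$ is the least dilatation so obtained on $F_g$, then $g\log\widehat\delta_g\to\log\mu^2$.
\end{thm}

\subsection{Veering triangulations}\label{veering-section}

We use Gu\'eritaud's description \cite{Gue} of Agol's triangulation \cite{Agol}. Regard the invariant foliations as horizontal and vertical. Lift them to the universal cover of $F^\circ$, take the metric completion, and call the added points \emph{singular}. No horizontal or vertical segment joins two singular points. The group $\pi_1(M^\circ)$ acts on this space. It multiplies widths by powers of $\lambda$ and preserves the signs of slopes.

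A maximal rectangle without interior singular points has one singular point on each side. Call them $W,E,N,S$ according to their compass positions. Assign to the rectangle an ideal tetrahedron with these vertices. The two faces containing $WE$ are \emph{lower}, and the two containing $NS$ are \emph{upper}. Every face is an upper face of exactly one tetrahedron and a lower face of exactly one. The resulting complex descends to a finite ideal triangulation of $M^\circ$.

The \emph{color} of an edge is the sign of its slope. Following Futer and Gu\'eritaud \cite{FG}, a tetrahedron is a \emph{hinge} if $WE$ and $NS$ have different colors. We call the other tetrahedra \emph{crossings}.

\section{Main estimates}\label{main-section}

The theorems will be deduced from the following proposition.

\begin{prop}\label{key-prop}
Suppose that $M^\circ$ has at least three cusps and is not the magic manifold. Then
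\begin{equation}\label{uniform-eqn}
\Bigl(\sum_cP_c\Bigr)\log\lambda\ge5.76,
\end{equation}
and for any two distinct cusps $c_1,c_2$,
\begin{equation}\label{weighted-eqn}
\Bigl(3P_{c_1}+3P_{c_2}+\sum_{c\ne c_1,c_2}P_c\Bigr)\log\lambda\ge10.
\end{equation}
\end{prop}

Section~\ref{runs-section} organizes the faces of the triangulation into runs, and Section~\ref{ineq-section} turns these into an inequality. We prove Proposition~\ref{key-prop} in Sections~\ref{six-section} and~\ref{four-section}, and the theorems in Section~\ref{proofs-section}.

\subsection{Runs}\label{runs-section}

The smallest rectangle containing a face has one vertex of the face at a corner, one inside a vertical side and one inside a horizontal side. Call these the \emph{apex}, \emph{tail} and \emph{head} respectively. The edge from the tail to the head is the \emph{base}. Write faces as triples (tail, head, apex). If $WE$ has positive slope, the faces of a tetrahedron are
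\begin{equation}\label{faces-eqn}
\begin{array}{lll}
\text{lower:}&(W,S,E),&(E,N,W),\\
\text{upper, in a crossing:}&(W,S,N),&(E,N,S),\\
\text{upper, in a hinge:}&(W,N,S),&(E,S,N).
\end{array}
\end{equation}
For negative slope, interchange $N$ and $S$. We call $W,E$ the tails and $N,S$ the heads of the tetrahedron.

At each crossing, join each lower face to the upper face with the same base. Since edges have finite degree, this divides the faces into finite sequences, which we call \emph{runs}. A run starts at a hinge, passes through $k\ge0$ crossings, and ends at a hinge. It has a well-defined tail, head and base, and its \emph{color} is that of its base. The two runs through a crossing have the same color, and are said to \emph{cross}. They may coincide, in which case that run passes through the crossing twice.

For a run $\ell$, let $\ell^*$ be the other run starting at the same hinge, and let its \emph{partner} $\bar\ell$ be the other run ending at the same hinge. Two runs leave the hinge where $\ell$ ends. Let $\nu\ell$ be the one with the same tail vertex as $\ell$. The other one, $\nu'\ell=\nu\bar\ell$, has the same head vertex as $\ell$. Both permutations $\nu$ and $\nu'$ change color. So their cycles have even length, and for some $m$ there are $2m$ hinges and $2m$ runs of each color.

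By \eqref{faces-eqn}, the triangulation is determined by $\nu$, the partners, and the ordered crossings along the runs. Replacing $\Phi$ by $\Phi^{-1}$ exchanges horizontal with vertical. This reverses the runs and exchanges tails with heads.

View each run as an arrow from the cusp of its tail to the cusp of its head.

\begin{lem}\label{walk-lem}
If $\ell$ crosses $\ell_1,\dots,\ell_k$ in this order, then
$$\sW(\ell)=(\ell^*,\ell_1,\dots,\ell_k,\bar\ell)$$
is a walk: the head of each term is the tail of the next.
\end{lem}

\begin{proof}
Follow the apex along $\ell$ using \eqref{faces-eqn}. It starts at the head of $\ell^*$, moves at the $i$th crossing from the tail to the head of $\ell_i$, and ends at the tail of $\bar\ell$.
\end{proof}

Lift a run $\ell$ together with the runs that it meets. Let $w_\ell$ be the width of its base, and $v_\ell$ the width of its last face. By \eqref{faces-eqn}, the first face has width $w_{\nu^{-1}\ell}$, and the $i$th crossing reduces the width of the face by $w_{\ell_i}$. Therefore
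\begin{equation}\label{width-eqn}
w_{\nu^{-1}\ell}=v_\ell+w_{\ell_1}+\dots+w_{\ell_k},\qquad v_\ell=v_{\bar\ell}=w_\ell+w_{\nu\bar\ell}.
\end{equation}
Ratios of these widths do not depend on the lift. Put $X_\ell=\log(w_\ell/w_{\nu\ell})$. The cycles of $\nu$ correspond to ladders in the sense of \cite{FG}, and we need the following description of them.

\begin{lem}\label{prong-lem}
For each cusp $c$, the sum of $X_\ell$ over the runs with tail $c$ is $P_c\log\lambda$. Every cusp is the tail of a run of each color, and the head of a run of each color.
\end{lem}

\begin{proof}
Each face contains the initial segment of exactly one horizontal prong, and this prong issues from its tail. Fix a lifted horizontal prong $r$. Push its initial segment of length $y$ upward and downward until it meets singular points. These two points and the origin of $r$ span a face entered by $r$. Every such face arises in this way, by taking $y$ to be its width.

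As $y$ decreases, the face changes by moving from a lower face of a tetrahedron to the upper face with the same tail. So the faces entered by $r$ form a single $\nu$--orbit of lifted runs. Cycles of $\nu$ thus correspond bijectively to $\Phi$--orbits of horizontal prongs.

If the prong has period $P$, the stabilizer of $r$ in $\pi_1(M^\circ)$ is generated by an element multiplying widths by $\lambda^{P}$. Hence the sum of $X_\ell$ over the cycle telescopes to $P\log\lambda$. This proves the statements on tails. For heads, use $\Phi^{-1}$.
\end{proof}

\subsection{An inequality for the dilatation}\label{ineq-section}

For $a_i\ge0$ with sum $a$, put $H(a_1,\dots,a_n)=a\log a-\sum a_i\log a_i$, where $0\log0=0$. If positive numbers $y_i$ have sum $y$, concavity of the logarithm gives
\begin{equation}\label{log-eqn}
\sum_i a_i\log(y/y_i)\ge H(a_1,\dots,a_n).
\end{equation}
The next proposition is an instance of the variational principle for entropy.

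\begin{prop}\label{flow-prop}
Choose numbers $\omega_c\ge2t_c\ge0$ for each cusp, and let $\omega_\ell,t_\ell$ be their values at the tail of $\ell$. Give each crossing a nonnegative \emph{load}. Let $f_1,\dots,f_k$ be the loads along a run $\ell$, and assume that
$$s_\ell=\omega_\ell-2t_\ell-(f_1+\dots+f_k)\ge0$$
for every $\ell$. Then
$$
\sum_c\omega_cP_c\log\lambda\ \ge\ \sum_\ell\bigl(H(s_\ell+t_\ell,f_1,\dots,f_k)+H(s_\ell,t_{\bar\ell})\bigr).
$$
\end{prop}

\begin{proof}
Applying \eqref{log-eqn} to the two equations \eqref{width-eqn} gives
\begin{align*}
(s_\ell+t_\ell)\log\frac{w_{\nu^{-1}\ell}}{v_\ell}+\sum_if_i\log\frac{w_{\nu^{-1}\ell}}{w_{\ell_i}}&\ge H(s_\ell+t_\ell,f_1,\dots,f_k),\\
s_\ell\log\frac{v_\ell}{w_\ell}+t_{\bar\ell}\log\frac{v_{\bar\ell}}{w_{\nu\bar\ell}}&\ge H(s_\ell,t_{\bar\ell}).
\end{align*}
Sum over $\ell$, and reindex the terms containing $t_{\bar\ell}$. The left side becomes
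$$
\sum_\ell\Bigl((\omega_\ell-t_\ell)X_{\nu^{-1}\ell}+t_\ell X_\ell+\sum_if_i\log\frac{w_\ell}{w_{\ell_i}}\Bigr).
$$
In the inner sums, the two terms coming from one crossing cancel. Since $\omega_\ell$ and $t_\ell$ are $\nu$--invariant, the rest equals $\sum\omega_\ell X_\ell$. Now apply Lemma~\ref{prong-lem}.
\end{proof}

\begin{cor}\label{hinge-cor}
If there are $2m$ hinges, then $\lambda^{|\chi(F^\circ)|}\ge\mu^{2m}$.
\end{cor}

\begin{proof}
Take $\omega_c=\mu+2$, $t_c=1$ and zero loads. Each of the $4m$ runs contributes $H(\mu,1)=(\mu+2)\log\mu$.
\end{proof}

From now on each cusp is declared \emph{light}, with $(\omega_c,t_c)=(11,3)$, or \emph{heavy}, with $(\omega_c,t_c)=(33,9)$. A run is light or heavy according to its tail. Put
$$Q=\sum_c\omega_cP_c\log\lambda.$$
Inequality \eqref{uniform-eqn} says that $Q\ge63.36$ when all cusps are light. Inequality \eqref{weighted-eqn} says that $Q\ge110$ when exactly two are heavy.

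Let $u$ be the number of heavy runs, and $d$ the number of hinges with two heavy tails. With zero loads, the two runs ending at a hinge contribute
\begin{gather*}
2H(5,3)=10.5850\ldots,\qquad H(15,3)+H(5,9)=17.2346\ldots,\\
\text{or}\qquad 2H(15,9)=31.7550\ldots,
\end{gather*}
according as none, one or both are heavy. So Proposition~\ref{flow-prop} gives
\begin{equation}\label{base-eqn}
Q\ge21.17\,m+6.649\,u+7.87\,d+G,
\end{equation}
where $G$ is the sum over all runs of the \emph{gains}
$$H(s_\ell+t_\ell,f_1,\dots,f_k)+H(s_\ell,t_{\bar\ell})-H(\omega_\ell-2t_\ell,t_{\bar\ell}).$$
Loads are zero unless specified, and a run with only zero loads has gain zero. Table~\ref{gain-table} lists the gains that we need, rounded down.

\begin{table}[ht]
\begin{tabular}{l|cc|cc}
&\multicolumn{2}{c|}{$\ell$ light}&\multicolumn{2}{c}{$\ell$ heavy}\\
nonzero loads&$\bar\ell$ light&$\bar\ell$ heavy&$\bar\ell$ light&$\bar\ell$ heavy\\ \hline
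$1$&2.50&&&\\
$1,1,1$&6.66&&&\\
$1,1,1,1$&8.04&&&\\
$2$&3.36&2.12&6.49&5.89\\
$2,2$&5.27&2.44&12.75&11.47\\
$5$&&&11.19&\\
$9$&&&13.49&10.09\\
$6,6$&&&21.00&15.82\\
$4,4,5$&&&26.01&
\end{tabular}
\caption{Gain of a run $\ell$}\label{gain-table}
\end{table}

Call a crossing \emph{heavy} if both runs through it are heavy. Give it load $9$ if these runs are distinct and load $6$ if they coincide. This yields $G\ge15.82$, and $G\ge21$ if $d=0$. A crossing of a heavy run with a light run, given load $2$, yields $G\ge8.01$.

\begin{lem}\label{force-lem}
Suppose that $d=0$ and that a heavy run $\ell$ has a heavy head. Then $\nu\ell$ passes through a heavy crossing.
\end{lem}

\begin{proof}
The walk $\sW(\nu\ell)$ begins with $\nu'\ell$, whose head is heavy. So its second term is a heavy run. Its last term is the partner of $\nu\ell$, which is light because $d=0$. Thus the second term comes from a crossing.
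\end{proof}

\subsection{Triangulations with at least six hinges}\label{six-section}

\begin{lem}\label{six-lem}
Proposition~\ref{key-prop} holds when $m\ge3$.
\end{lem}

\begin{proof}
With all cusps light, \eqref{base-eqn} gives $Q\ge63.51$. Now let two cusps be heavy, so that $u\ge4$ is even. If $m\ge4$, then $Q>111$ with zero loads. The same holds for $m=3$ if $u\ge8$, or if $u=6$ and $d\ge1$. Three cases remain, all with $m=3$.

\emph{Case $u=4$, $d=2$.} All four heavy runs start and end at the same two hinges. Since the triangulation is connected, one of them crosses a light run. Hence $Q\ge105.84+8.01>110$.

\emph{Case $u=4$, $d=1$.} Here $Q\ge97.97+G$, so one heavy crossing suffices. Suppose there is none. Let $\beta_1,\beta_2$ end at the hinge with two heavy tails, and put $\alpha_i=\nu\beta_i$. Then $\beta_i=\nu\alpha_i$, the tails of $\beta_1,\beta_2$ are the two heavy cusps, and the partners of $\alpha_1,\alpha_2$ are light.

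If $\alpha_1$ had a heavy head, the second term of $\sW(\alpha_2)=(\alpha_1,\dots,\bar\alpha_2)$ would give a heavy crossing. So $\alpha_1$, and likewise $\alpha_2$, has a light head. The walk $\sW(\beta_1)=(\nu'\alpha_1,\dots,\beta_2)$ therefore shows that $\beta_1$ crosses a run whose head is the tail of $\beta_2$. Similarly $\beta_2$ crosses a run whose head is the tail of $\beta_1$. These two runs are light and distinct. So $G\ge16.02$, which suffices.

\emph{Case $d=0$.} Here $Q\ge90.10+G$. At a hinge, each tail is joined to each head by the base of a run. So if some hinge has both a heavy tail and a heavy head, Lemma~\ref{force-lem} gives $G\ge21$, which suffices.

Otherwise, since at least four hinges have a heavy tail, at most two have a heavy head. At least four runs have a heavy head. So exactly four do, and two hinges have two heavy heads each. Then $\Phi^{-1}$ falls under the first case, and it has the same value of $Q$.
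\end{proof}

\subsection{Triangulations with four hinges}\label{four-section}

Assume that there are at least three cusps. Then $\nu$ and $\nu'$ each have at least three cycles, so $m\ge2$. In this subsection $m=2$. By \eqref{base-eqn} it is enough to find loads with
\begin{equation}\label{need-eqn}
\begin{array}{ll}
G\ge21.02&\text{when all cusps are light,}\\
G\ge41.07&\text{when two cusps are heavy and }d=0,\\
G\ge25.33&\text{when two cusps are heavy and }d\ge2.
\end{array}
\end{equation}
In both configurations of the next lemma $d$ is even.

\begin{lem}\label{types-lem}
The hinges can be named $A_1,B_1,A_2,B_2$ so that the runs of one color are $\alpha_1,\alpha_3$ from $A_1$ to $B_1$ and $\alpha_2,\alpha_4$ from $A_2$ to $B_2$, and one of the following holds.
\begin{enumerate}
\item[(I)] For $i=1,2$, both runs leaving $B_i$ end at $A_i$.
\item[(II)] The other runs are $\beta_1$ from $B_1$ to $A_1$, $\beta_2$ from $B_2$ to $A_2$, $\beta_3$ from $B_1$ to $A_2$, and $\beta_4$ from $B_2$ to $A_1$, and
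$$
\nu=(\alpha_1\beta_1)(\alpha_2\beta_2)(\alpha_3\beta_3\alpha_4\beta_4),\qquad
\nu'=(\alpha_3\beta_1)(\alpha_4\beta_2)(\alpha_1\beta_3\alpha_2\beta_4).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ and $U'$ be the sets of runs on $2$--cycles of $\nu$ and of $\nu'$. Each contains at least four of the eight runs. Suppose that they are disjoint, and hence complementary. Then $U$ is invariant under $\nu$ and $\nu'$, so it has the form $\{\ell,\bar\ell,\nu\ell,\nu\bar\ell\}$, and the last two runs are partners. This gives $\nu'\nu'\ell=\ell$, a contradiction.

So some run $\beta_1$, say from $B_1$ to $A_1$, lies in $U\cap U'$. Both runs leaving $A_1$ then end at $B_1$, and the other two runs of their color go from $A_2$ to $B_2$. If the second run leaving $B_1$ ends at $A_1$, we have (I). Otherwise the runs are as in (II). The second $2$--cycle of $\nu$ must then contain $\beta_2$, and this determines $\nu$ and $\nu'$ up to naming.
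\end{proof}

If $\ell^*=\bar\ell$, then $\sW(\ell)$ begins and ends with $\bar\ell$. We then identify its first and last terms and regard it as a closed walk through $\bar\ell$. This applies to all runs in case (I), and to the $\alpha_i$ in case (II). In particular, each of these runs lies on a closed walk.

\begin{lem}\label{I-lem}
In case {\rm(I)}, inequalities \eqref{uniform-eqn} and \eqref{weighted-eqn} hold.
\end{lem}

\begin{proof}
Call the four runs between $A_i$ and $B_i$ a \emph{half}. If the tails of $A_i$ lie at cusps $a,b$ and its heads at $a',b'$, this half consists of arrows $a\to a'$, $b\to b'$ of one color and $a\to b'$, $b\to a'$ of the other. Since there are at least three cusps, in each color at most one cusp has two outgoing arrows and at most one has two incoming arrows.

\emph{Suppose first that every run crosses some run other than its partner.} Choose a minimal set of such crossings meeting all runs. A run can use either one self-crossing or at most one crossing with each of the two runs of its color in the other half. So it passes once or twice through the chosen set. Give the chosen crossings load $2$. With all cusps light we get $G\ge8(3.36)$. With two heavy cusps we get $G\ge4(5.89)+4(2.12)$, which settles $d\ge2$.

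Let two cusps be heavy and $d=0$. Then every hinge has exactly one heavy tail. So of the two runs at any head of a hinge, exactly one is heavy. The hinges have at least four heavy heads in total, so at least two heavy runs have heavy heads. By Lemma~\ref{force-lem}, two heavy runs pass through heavy crossings. If each crosses itself, then $G\ge42$. Otherwise two distinct heavy runs cross. Give that crossing load $9$, and keep the loads $2$ only in the other color. Then $G\ge2(13.49+6.49+2.12)>44$.

\emph{Suppose instead that some run $x$ crosses no run other than $y=\bar x$.} Then $\sW(x)$ contains only $y$, so the arrow $y$ is a loop. Also $x$ occurs in no walk other than $\sW(y)$.

We claim that $x$ is a loop. If not, let $z\ne x$ follow $x$ in $\sW(y)$. The closed walk $\sW(\bar z)$ contains $z$ but not $x$, so the head of $x$ has two incoming arrows. In the same way the tail of $x$ has two outgoing arrows. These cusps are different, so the cusp of the loop $y$ has only one incoming or only one outgoing arrow. A closed walk containing $y$ therefore contains nothing else. But $z$ crosses $y$, so $\sW(z)$ contains both $y$ and $\bar z\neq y$. This proves the claim.

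Thus the half containing $x$ has tails $a,b$ and heads $a,b$. By connectedness, some closed walk meets both halves. So the other half has a tail, say $b$, in $\{a,b\}$, and also a head in $\{a,b\}$. As there are at least three cusps, $a\ne b$, and its remaining tail and head lie at a third cusp $c$. It has no head at $a$, because in the color of $x$ the only arrow leaving $a$ is a loop. So it has tails $b,c$ and heads $b,c$.

Consider the partners $a\to b$ and $b\to a$. They are the only arrows of their color at $a$, so a closed walk containing one contains the other. Hence each of them crosses itself. The same holds for $b\to c$ and $c\to b$. With all cusps light, load $2$ on these four self-crossings gives $G\ge4(5.27)=21.08$. With two heavy cusps, at least two of the four are heavy. Load $6$ on those two gives $G\ge31.64$, and $G\ge42$ if $d=0$. This verifies \eqref{need-eqn}.
\end{proof}

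\begin{lem}\label{II-lem}
In case {\rm(II)}, inequalities \eqref{uniform-eqn} and \eqref{weighted-eqn} hold, except for at most one triangulation.
\end{lem}

\begin{proof}
There are exactly three cusps. Let $1,2,3$ be the tails of $\alpha_1,\alpha_2,\alpha_3$. The common head of $\alpha_1$ and $\alpha_2$ is not $1$, since otherwise $\alpha_2$ would lie on no closed walk. Likewise it is not $2$, so it is $3$. The walk $\sW(\beta_3)$ leads from $\beta_1$ to $\beta_2$, so $\beta_1$ is not a loop. The arrows are therefore
\begin{gather*}
\alpha_1\colon1\to3,\quad\alpha_4\colon3\to1,\quad\alpha_2\colon2\to3,\quad\alpha_3\colon3\to2,\\
\beta_1\colon1\to2,\quad\beta_2\colon2\to1,\quad\beta_3,\beta_4\colon3\to3.
\end{gather*}

Let $K_{ij}$ count the occurrences of $\alpha_j$ in the closed walk $\sW(\alpha_i)$. This matrix is symmetric, and $K_{i1}=K_{i4}$ and $K_{i2}=K_{i3}$ for all $i$. Hence
$$
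K_{12}=K_{13}=K_{24}=K_{34}=p\ge1,\quad K_{11}=K_{14}=K_{44},\quad K_{22}=K_{23}=K_{33}.
$$
Write $\ell\times\ell'$ for a crossing of $\ell$ with $\ell'$. There are $p$ crossings of each of the types $\alpha_1\times\alpha_2$ and $\alpha_3\times\alpha_4$, and $p-1$ of each of the types $\alpha_1\times\alpha_3$ and $\alpha_2\times\alpha_4$.

The walks of $\beta_1,\beta_2$ contain only $\beta_3,\beta_4$. The walks of $\beta_3,\beta_4$ alternate between $\beta_1$ and $\beta_2$, starting with one and ending with the other. So if there is any crossing in this color, then $\beta_3$ or $\beta_4$ crosses both $\beta_1$ and $\beta_2$.

If the only crossings are one $\alpha_1\times\alpha_2$ and one $\alpha_3\times\alpha_4$, the triangulation is determined. This is the exception. Otherwise, up to the symmetry exchanging the subscripts $1\leftrightarrow2$ and $3\leftrightarrow4$, one of the three cases below occurs.

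If cusp $3$ is heavy, then $u=6$, $d=2$, and the heavy crossing $\alpha_3\times\alpha_4$ gives $Q\ge97.97+15.82>110$. So we need only treat all cusps light, and cusps $1,2$ heavy, where $d=0$. Each load below is placed on a single crossing of the stated type, unless two are specified.

\emph{Case $p\ge2$.} With all cusps light, put load $1$ on two $\alpha_1\times\alpha_2$, two $\alpha_3\times\alpha_4$, one $\alpha_1\times\alpha_3$ and one $\alpha_2\times\alpha_4$. Then $G\ge4(6.66)$. With $1,2$ heavy, put load $6$ on two $\alpha_1\times\alpha_2$. Then $G\ge42$.

\emph{Case $K_{11}>0$.} With all cusps light, put load $1$ on $\alpha_1\times\alpha_1$, $\alpha_1\times\alpha_4$, $\alpha_4\times\alpha_4$, $\alpha_1\times\alpha_2$ and $\alpha_3\times\alpha_4$. Then $G\ge2(8.04+2.50)=21.08$. With $1,2$ heavy, put loads $4$, $5$, $2$ on $\alpha_1\times\alpha_1$, $\alpha_1\times\alpha_2$, $\alpha_3\times\alpha_4$ respectively. Then $G\ge26.01+11.19+2(2.12)=41.44$.

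\emph{Case $\beta_3$ crosses $\beta_1$ and $\beta_2$.} Put load $2$ on $\beta_3\times\beta_1$ and $\beta_3\times\beta_2$. With all cusps light, also put load $2$ on $\alpha_1\times\alpha_2$ and $\alpha_3\times\alpha_4$. Then $G\ge6(3.36)+5.27$. With $1,2$ heavy, instead put load $9$ on $\alpha_1\times\alpha_2$. Then $G\ge2(13.49+6.49)+2.44=42.40$.

In each case \eqref{need-eqn} holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key-prop}]
By Lemmas~\ref{six-lem}--\ref{II-lem}, the two inequalities hold whenever there are at least three cusps, with at most one exceptional triangulation. The fibration $(1,1,0)$ of the magic manifold has three cusps and
$$\sum_cP_c\log\lambda=4\log(2+\sqrt3)<5.27.$$
So the exception is a triangulation of the magic manifold.
\end{proof}

\subsection{Bounds on least dilatations}\label{proofs-section}

\begin{proof}[Proof of Theorem~\ref{punctured-thm}]
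If $M^\circ$ has two cusps, then $F=F^\circ$ and Theorem~\ref{HT-thm} applies. Suppose it has more and is not the magic manifold. Take $c_1,c_2$ to be orbits of punctures. Then \eqref{euler-eqn} and \eqref{weighted-eqn} give
\begin{equation}\label{five-eqn}
|\chi(F)|\log\lambda\ge\tfrac53>2\log\lambda_0=1.6628\ldots.
\end{equation}

Now let $M^\circ$ be the magic manifold, with fibration $(x,y,z)$, and put $n=x+y-z$. By \eqref{magic-eqn},
\begin{equation}\label{cosh-eqn}
\lambda^{n/2}+\lambda^{-n/2}=\lambda^{x-n/2}+\lambda^{n/2-x}+\lambda^{y-n/2}+\lambda^{n/2-y}\ge4.
\end{equation}
Let $p$ be the number of interior singularities, so that $|\chi(F)|=n-p$. They form at most one orbit. If $p\le n/3$, then \eqref{cosh-eqn} gives $|\chi(F)|\log\lambda\ge\frac43\log(2+\sqrt3)>1.75$.

If $p>n/3$, the orbit has more than $n$ prongs in total. Since $x,y<n$, it is the third cusp. So $p$ divides $n$, and $k_cp=2n-(x+y)<2n$. This forces $p=n/2$, $k_c=3$ and $x+y=n/2$. Put $t=\lambda^{n/4}$. Convexity in \eqref{cosh-eqn} gives $t^2+t^{-2}\ge2(t+t^{-1})$, so $t\ge\lambda_0$ and $\lambda^{|\chi(F)|}=t^2\ge\lambda_0^2$. Equality holds for $(1,1,-2)$, where $F$ is a twice-punctured torus.
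\end{proof}

\begin{proof}[Proof of Theorem~\ref{golden-thm}]
Hironaka's examples \cite{Hir} have $\lambda^g\to\mu^2$. They come from fibrations of the exterior of the link $6^2_2$ by filling in at most four punctures, and they have no other singularities. The linking number is nonzero, so restriction of first cohomology to either cusp is injective. Hence only multiples of the fibered class extend over the filling, and the examples are acyclic. This gives $\limsup g\,\delta(\Gamma_g)\le\log\mu^2$.

Suppose that $\phi_j\in\Gamma_{g_j}$, with $g_j$ strictly increasing, satisfy $\lim g_j\log\lambda(\phi_j)<\log\mu^2$. A closed manifold with first Betti number one fibers in at most one genus, so Lemma~\ref{short-lem} applies. Let $c_1,c_2$ be the two orbits that it provides. By Theorems~\ref{HT-thm} and~\ref{KKT-thm}, $M^\circ$ has at least three cusps and is not the magic manifold.

Drop the index $j$. Put $P=P_{c_1}+P_{c_2}$, let $P'$ be the sum of the other $P_c$, and let $n_3$ be the number of three-pronged singularities. In \eqref{euler-eqn}, the orbits $c_1,c_2$ contribute $3P-o(g)$. Any other orbit contributes at least $\frac32P_c$ if $k_c\ge4$, and exactly $\frac32P_c-\frac32n_c$ if $k_c=3$. So Proposition~\ref{key-prop} gives
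$$
\bigl(12g+\tfrac32n_3+o(g)\bigr)\log\lambda\ge\bigl(\tfrac34(3P+P')+\tfrac34(P+P')\bigr)\log\lambda\ge11.82.
$$
Since $n_3\le g/6$, we get $\lim g\log\lambda\ge11.82/12.25>0.964>\log\mu^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Suppose that infinitely many mapping tori arise from classes with $\lambda^{g-1}\le2.3$. Apply Lemma~\ref{short-lem}, and puncture the two orbits that it provides. This gives surfaces $F$ with $|\chi(F)|=2g+o(g)$. By Theorems~\ref{HT-thm} and~\ref{KKT-thm}, $M^\circ$ has at least three cusps and is not the magic manifold. Then \eqref{five-eqn} gives
$$\liminf\,(g-1)\log\lambda\ge\tfrac56>\log2.3=0.8329\ldots,$$
a contradiction. So $\sE$ exists.

The members of $\sE$ with first Betti number one account for only finitely many genera, which gives the lower bound for $\sM_{g,\mathrm{ac}}$. The upper bound follows from Theorem~\ref{golden-thm}.
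\end{proof}

\section{Further discussion and questions}\label{discussion-section}

The proof of Theorem~\ref{golden-thm} uses acyclicity in the lower bound only to make the mapping tori distinct. So a sequence of counterexamples to the golden ratio conjecture would have a subsequence of one of two kinds. Either all its terms are fibrations of one closed manifold, or all have more than $g/6$ three-pronged singularities and $\lambda^{g-1}>2.3$. In both cases the veering triangulations are restricted.

\begin{cor}
If $\phi\in\sM_g$ is pseudo-Anosov and $\lambda(\phi)^{g-1}<\mu^2$, then its veering triangulation has at most ten hinges.
\end{cor}

\begin{proof}
Corollary~\ref{hinge-cor} gives $\mu^{2m}\le\lambda(\phi)^{6g-6}<\mu^{12}$.
\end{proof}

For fibrations of a single closed manifold, the boundary slopes do not vary, and the argument of Lemma~\ref{short-lem} gives no short orbits.

\begin{ques}
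Does every fibration of a closed hyperbolic $3$--manifold with first Betti number at least two satisfy $\lambda^{g-1}\ge\mu^2$?
\end{ques}

Sequences of the second kind would be excluded if \eqref{weighted-eqn} held with $24\log\mu=11.549\ldots$ in place of $10$. For this purpose the inequality is needed only for fibrations in which the cusps other than $c_1,c_2$ really have at least three prongs per point. This is an arithmetic condition on boundary slopes, and our estimates use it only for the magic manifold.

\begin{ques}
Is the Whitehead link exterior the only hyperbolic $3$--manifold with at least two cusps that has a fibration with $\lambda^{|\chi|}<\mu^4$?
\end{ques}

A positive answer would remove the restriction on three-pronged singularities from Theorem~\ref{golden-thm}.

\end{document}
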